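# A spectral gap for the environment seen from the particle, without smallness or incompressibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk on $\mathbb Z^d$ driven by a Markov environment with an $L^2$ spectral gap, such as the East model. We prove that the environment seen from the walker also has a spectral gap, in every dimension and at every strength of the interaction. We deduce a law of large numbers, annealed and quenched invariance principles, and analyticity of the speed and diffusivity. For this class of environments, a central limit theorem was known only perturbatively, and a non-perturbative law of large numbers only for $d=1$. The method also gives the invariance principle for a tracer in a compressible Gaussian Markov flow on $\mathbb R^d$, with or without molecular diffusion.

## 1. Introduction

### 1.1 The problem

Let $\mathbb G$ be $\mathbb Z^d$ or $\mathbb R^d$, acting measurably on a Polish space $\Omega$ by shifts $\tau_x$. The *environment* $\omega=(\eta_t)_{t\ge0}$ is a stationary càdlàg Markov process on $\Omega$ with shift-invariant law and one-time marginal $\mu$. Write $\|\cdot\|_p$ for the norm of $L^p(\mu)$. We assume a spectral gap:

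$$|\operatorname{Cov}(f(\eta_0),g(\eta_t))|\le\rho(t)\|f\|_2\|g\|_2,\qquad \rho(t)=C_0e^{-\gamma t},\quad\gamma>0.\tag{G}$$

A Poincaré inequality implies (G), and reversibility is not needed. Examples include high-temperature Glauber dynamics, and the East and FA-1f models at every density in $(0,1)$ [CMRT]. The last two have frozen configurations, so they do not mix uniformly in the initial state.

Take $\mathbb G=\mathbb Z^d$. Given $\omega$, the walk $X$ starts at $0$ and jumps from $x$ to $x+z$, $z\neq0$, at rate $r(\tau_x\eta_t,z)$. The rates are measurable and satisfy

$$\sum_z|z|^2\,\bar r(z)<\infty,\qquad \bar r(z):=\sup_\eta r(\eta,z).\tag{R}$$

We write $P^\omega$ for the quenched law, $\mathbb P$ for the joint law, and $\xi_t=\tau_{X_t}\eta_t$ for the environment seen from the particle. Does $X$ satisfy a law of large numbers (LLN) and a central limit theorem (CLT)?

### 1.2 Previous results

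- **Weak interaction.** Komorowski and Olla [KO] and Avena, Blondel and Faggionato [ABF] treat environments with a spectral gap perturbatively. Under (R), [ABF] proves the LLN and an annealed invariance principle when the generator of $\xi$ differs from one preserving $\mu$ by an operator of norm smaller than the gap.
- **Dimension one.** Blondel, Hilário and Teixeira [BHT] prove the LLN, with polynomial deviation bounds, for nearest-neighbour walks on $\mathbb Z$. Their decoupling hypothesis includes environments with a spectral gap. They note that their use of non-crossing paths obstructs an extension to higher dimensions, and they leave the fluctuations as an open question. Allasia [Al] extends the LLN to finite-range walks on $\mathbb Z$.
- **Other hypotheses.** Limit theorems in all dimensions are known when mixing is uniform over initial states or over the walker's past observations [AHR, RV, BV]. Quenched CLTs were obtained under stronger assumptions of this kind; see [DKL, DL]. The criterion of [ABBT] allows non-uniform mixing, but requires a model-specific regeneration field.

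To my knowledge, the LLN under (G) for $d\ge2$, and the CLT for every $d\ge1$, were open beyond the perturbative regime.

### 1.3 New results

Constants $C,c>0$ may change from line to line.

**Theorem A.** *Assume* (G) *and* (R), *with* $d\ge1$ *arbitrary.*

1. *The process $\xi$ has an invariant law $\nu=h\mu$, with $h\in L^2(\mu)$ and $h>0$ a.e., such that*
$$\big\|\mathbb E[g(\xi_t)\mid\eta_0]-\nu(g)\big\|_2\le Ce^{-ct}\|g\|_2 .$$
2. *There are a deterministic vector $v$ and matrix $\Sigma$ such that $X_t/t\to v$ a.s., and $n^{-1/2}(X_{nt}-ntv)_{t\in[0,1]}$ converges in law to Brownian motion with covariance $\Sigma$. The convergence holds under $\mathbb P$, and also conditionally on $\mu$-a.e. $\eta_0$.*
3. *If the vectors $z$ with $r(\cdot,z)>0$ $\mu$-a.e. span $\mathbb R^d$, then $\Sigma$ is positive definite.*
4. *If $r_0,r_1$ satisfy* (R), *then $v$ and $\Sigma$ for the rates $(1-u)r_0+ur_1$ are real-analytic in $u\in[0,1]$.*
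5. *If $\sum_ze^{\alpha|z|}\bar r(z)<\infty$ for some $\alpha>0$, then $\mathbb P(|X_n-nv|\ge\varepsilon n)\le Ce^{-c\varepsilon^2n}$ for $n\in\mathbb N$ and $0<\varepsilon\le1$.*

No ellipticity is assumed except in part 3.

A quenched result needs some spatial independence, since (G) allows environments that are constant in space. Let $\Omega=S^{\mathbb Z^d}$. We require that, for some $\alpha,\beta>0$,

$$\mathbb E\,|\operatorname{Cov}(F,F'\mid\eta_0)|\le CL^\alpha|x-y|^{-\beta}\tag{F}$$

whenever $L\ge1$, $x\ne y$, and $F,F'$ are bounded by $1$ and depend on $\omega$ only in $[0,L]\times B(x,L)$ and $[0,L]\times B(y,L)$, respectively.

Every particle system with bounded finite-range rates satisfies (F) with $\alpha=\beta=1$. Indeed, for $|x-y|\ge CL$, the graphical construction makes $F$ and $F'$ functions of $\eta_0$ and disjoint families of clocks, outside an event of probability at most $Ce^{-c|x-y|}$. For $|x-y|<CL$ the bound is trivial.

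**Theorem B.** *Assume* (G) *and* (F). *Suppose the rates are bounded, vanish for all but finitely many $z$, and depend on finitely many coordinates of $\eta$. Suppose also that $r(\cdot,z_0)>0$ $\mu$-a.e. for some $z_0\neq0$. Then the invariance principle of Theorem A holds under $P^\omega$ for a.e. $\omega$, with the same $v$ and $\Sigma$.*

For the last result, let $V:\mathbb R\times\mathbb R^d\to\mathbb R^d$ be a centred Gaussian field, with $V$ and $\nabla_xV$ continuous, and

$$\mathbb E[V(t,x)\otimes V(s,y)]=\int e^{-\gamma(k)|t-s|}e^{ik\cdot(x-y)}\,\hat R(dk).$$

Here $\hat R$ is a finite measure with values in the nonnegative Hermitian matrices, $\hat R(-dk)=\overline{\hat R(dk)}$, and $\gamma(k)=\gamma(-k)\ge\gamma_0>0$.

**Theorem C.** *Suppose $\hat R(\mathbb R^d)$ is invertible. Let $dX_t=V(t,X_t)\,dt+\sigma\,dB_t$ and $X_0=0$, where $\sigma\ge0$ and $B$ is an independent Brownian motion. Then part 2 of Theorem A holds, with $\eta_t=V(t,\cdot)$, and $\Sigma$ is positive definite.*

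For divergence-free Markov fields the CLT is classical [FK]. For compressible fields of this type, the earlier results I know of require spatial periodicity; see the weak LLN in [KPS].

We do not treat environments without a gap. In particular, the exclusion process and the full decoupling class of [BHT] are not covered.

### 1.4 Method

We follow the scheme of Komorowski and Chojecki [KC, §§4–6]. They transfer the spectral gap of the velocity field to the environment seen from the particle. They then build correctors in $L^p$ by interpolation, and differentiate them with respect to a parameter.

Their transfer uses incompressibility, which makes the transport part of the generator antisymmetric. Our replacement is a counting bound. In time $s$ the particle effectively chooses among subexponentially many shifts, however strongly it interacts, while the environment decorrelates exponentially. This gives a Lasota–Yorke inequality between $L^2(\mu)$ and $L^1(\mu)$. We conclude with a weighted norm, as in Hairer and Mattingly's proof of Harris' theorem [HM2].

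Theorem C also uses the other main device of [KC], related to [HM1]: a displacement is produced by an explicit Cameron–Martin shift of the noise.

## 2. Transfer of the spectral gap

Let $dx$ denote counting or Lebesgue measure on $\mathbb G$. Suppose that $X_1$ has a conditional density $q(\eta_0,\eta_1,x)$ given $(\eta_0,\eta_1)$. This is automatic for walks, and is proved in Section 6 for flows.

Given $(\eta_n)_{n\in\mathbb N}$, the pieces of $\omega$ between consecutive integers are independent. Hence, conditionally on $(\eta_n)$, the sequence $(X_n)$ is a Markov chain whose step from $y$ at time $n$ has density $q(\tau_y\eta_n,\tau_y\eta_{n+1},\cdot)$. Let $q_n(x)$ be the resulting random density of $X_n$.

We will also use the joint Markov property. Given the history up to time $n$, the process $(\tau_{X_n}\eta_{n+t},X_{n+t}-X_n)_{t\geq 0}$ has the law of $(\eta_t,X_t)_{t\ge0}$ started from $\eta_0=\xi_n$. Null sets cause no difficulty, because the law of $(\eta_n,X_n)$ is absolutely continuous with respect to $\mu\otimes dx$ for $n\geq1$.

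Let $Qg=\mathbb E[g(\xi_1)\mid\eta_0]$, and let $T$ be its adjoint for the pairing $\langle f,g\rangle=\mu(fg)$. Then

$$\langle T^nf,g\rangle=\int_{\mathbb G}\mathbb E\big[f(\eta_0)\,q_n(x)\,g(\tau_x\eta_n)\big]\,dx.\tag{1}$$

The operator $T$ is a positive contraction of $L^1(\mu)$ and preserves integrals. We use two conditions.

**(P)** There is $\Lambda\subset\mathbb G$ with $0<|\Lambda|<\infty$ such that, almost surely, $q(\eta_0,\eta_1,x)>0$ for a.e. $x\in\Lambda$.

**(D)** $T$ is bounded on $L^2(\mu)$, and $\|T^sf\|_2\le\frac12\|f\|_2+N\|f\|_1$ for some $s\in\mathbb N$, some $N<\infty$, and all $f\in L^2(\mu)$.

**Lemma 1.** *Assume* (G), *and let $a\ge0$ be integrable on $\mathbb G$. There are functions $a_s$, with integrals $N_s<\infty$ satisfying $N_s^2\rho(s)\to0$, that have the following property. If all step densities of a time-inhomogeneous Markov chain on $\mathbb G$ are bounded by $a$, then its $s$-step displacement densities are bounded by $a_s$. Moreover, if $q(\cdot,\cdot,x)\le a(x)$, then* (D) *holds.*

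*Proof.* Fix $\varepsilon>0$ with $(1+\varepsilon)^2<e^\gamma$. Call a step $z$ *short* if $|z|\le M$ and $a(z)\le M$, and *long* otherwise. Choose $M$ so that $\tilde a=a\mathbf 1_{\rm long}$ has integral at most $\varepsilon$.

Fix the set of times at which long steps occur, and suppose it has $k<s$ elements. In the density of the path, bound each long factor by $\tilde a$ and the last short factor by $M$. Change variables from the last short step to the sum of all short steps, which lies in $B(0,Ms)$. Integrate out the other short steps in reverse chronological order; each integral is at most $1$.

These paths therefore contribute at most $M\,\tilde a^{*k}*\mathbf 1_{B(0,Ms)}$ to the displacement density. So we may take

$$a_s=\tilde a^{*s}+M\sum_{k<s}\binom sk\tilde a^{*k}*\mathbf 1_{B(0,Ms)},\qquad N_s\le Cs^d(1+\varepsilon)^s .$$

If $q\le a$, then (1), (G) and the shift invariance of $\mu$ give

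$$|\langle T^sf,g\rangle|\le\int a_s(x)\,\mathbb E\big[|f|(\eta_0)\,|g|(\tau_x\eta_s)\big]dx\le N_s\big(\|f\|_1+\rho(s)\|f\|_2\big)\|g\|_2 .$$

Taking first $s=1$ and then $s$ large proves (D). ∎

**Theorem 2.** *Assume* (G), (P) *and* (D). *There is a probability density $h\in L^2(\mu)$, positive a.e., with $Th=h$ and*

$$\|T^kf-\mu(f)h\|_2\le Ce^{-ck}\|f\|_2 .\tag{2}$$

*Proof.* Put $A=2N$, and fix a multiple $n\ge2s$ of $s$ with $\rho(n)\le1/(16A)$. Iterating (D) gives

$$\|T^nf\|_2\le A\|f\|_1+\tfrac14\|f\|_2.\tag{3}$$

Let $m_n$ be the $n$-fold convolution of the uniform density on $\Lambda$. By (P), shift invariance and Fubini's theorem, almost surely $q_n>0$ a.e. on $\{m_n>0\}$. The random variable

$$e_\kappa=\int\big(m_n(x)-q_n(x)/\kappa\big)_+dx\in[0,1]$$

therefore tends to $0$ a.s. as $\kappa\downarrow0$. Fix $\kappa\in(0,1)$ with $2\|e_\kappa\|_{L^2(\mathbb P)}\le1/(16A)$. Note that

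$$\int|q_n-\kappa m_n|\,dx=1-\kappa+2\kappa e_\kappa .$$

Let $\mu(f)=0$ and $|g|\le1$. In (1), write $q_n=(q_n-\kappa m_n)+\kappa m_n$. The first part contributes at most $(1-\kappa)\|f\|_1+2\kappa\|e_\kappa\|_{L^2(\mathbb P)}\|f\|_2$. Since $m_n$ is deterministic, (G) bounds the second part by $\kappa\rho(n)\|f\|_2$. Thus

$$\|T^nf\|_1\le(1-\kappa)\|f\|_1+\frac{\kappa}{8A}\|f\|_2.\tag{4}$$

The norm $\|f\|_*=\|f\|_1+\frac\kappa{2A}\|f\|_2$ is equivalent to $\|f\|_2$. By (3) and (4),

$$\|T^nf\|_*\le\Big(1-\frac\kappa2\Big)\|f\|_1+\frac\kappa{4A}\|f\|_2\le\Big(1-\frac\kappa2\Big)\|f\|_* .$$

So $T^k$ decays exponentially on the invariant subspace $L^2_0=\{f\in L^2(\mu):\mu(f)=0\}$. Applying this to $T1-1$ shows that $T^k1$ converges in $L^2$ to an invariant density $h$. Applying it to $f-\mu(f)h$ gives (2).

Finally, let $Z=\{h=0\}$. Then $\langle T^kh,\mathbf 1_Z\rangle=0$. By (1), the positivity of $q_k$ on $\{m_k>0\}$, and (G),

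$$0=\int m_k(x)\,\mathbb E[h(\eta_0)\mathbf 1_Z(\tau_x\eta_k)]\,dx\ge\mu(Z)-\rho(k)\|h\|_2 .$$

Letting $k\to\infty$ gives $\mu(Z)=0$. ∎

Put $\nu=h\mu$. By duality, $g\mapsto Q^kg-\nu(g)$ has norm at most $Ce^{-ck}$ on $L^2(\mu)$. Its norm on $L^\infty$ is at most $2$. Cauchy–Schwarz and Riesz–Thorin interpolation give

$$\|Q^kg-\nu(g)\|_{L^2(\nu)}\le\|h\|_2^{1/2}\,\|Q^kg-\nu(g)\|_4\le Ce^{-ck}\|g\|_4.\tag{5}$$

## 3. The corrector

**Proposition 3.** *Assume* (G), (P), (D), *and $\mathbb E[\sup_{t\le1}|X_t|^2\mid\eta_0]\in L^2(\mu)$. Then part 2 of Theorem A holds. If $\Lambda$ is not contained in an affine hyperplane up to a null set, then $\Sigma$ is positive definite.*

*Proof.* The measure $\mathbb P_\nu=h(\eta_0)\mathbb P$ is equivalent to $\mathbb P$. Under it, the blocks

$$\Theta_n=(\tau_{X_n}\eta_{n+t},\,X_{n+t}-X_n)_{0\le t\le1}$$

form a stationary sequence. This sequence is mixing, hence ergodic. Indeed, let $F$ be a bounded function of the first $k$ blocks, let $F'$ be a bounded function of the whole sequence, and set $g=\mathbb E[F'\mid\eta_0]$. By (5),

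$$\mathbb E_\nu[F\,F'(\Theta_n,\Theta_{n+1},\dots)]=\mathbb E_\nu[F\,Q^{n-k}g(\xi_k)]\longrightarrow\mathbb E_\nu F\;\mathbb E_\nu F'.$$

Let $b=\mathbb E[X_1\mid\eta_0]\in L^4(\mu)$ and $v=\nu(b)$. By (5), the corrector

$$\chi=\sum_{k\ge0}Q^k(b-v)$$

converges in $L^4(\mu)\subset L^2(\nu)$, and $\chi-Q\chi=b-v$. Hence

$$M_n=X_n-nv+\chi(\xi_n)-\chi(\xi_0)\tag{6}$$

is a martingale with stationary, ergodic, square-integrable increments under $\mathbb P_\nu$. Put $\Sigma=\mathbb E_\nu[M_1\otimes M_1]$.

The ergodic theorem gives $X_n/n\to v$ a.s. It also gives, almost surely, the convergence of the averaged conditional covariances to $\Sigma$ and the conditional Lindeberg condition. The martingale functional CLT therefore applies to $M$, conditionally on a.e. $\eta_0$.

Each of the sequences $\chi(\xi_n)$ and $\sup_{t\le1}|X_{n+t}-X_n|$ is identically distributed and square integrable under $\mathbb P_\nu$. By Borel–Cantelli, both are $o(\sqrt n)$ a.s. This transfers the limit theorems to $X_t$. Integrating over $\eta_0$ gives the statement under $\mathbb P$.

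Suppose $\ell\cdot\Sigma\ell=0$, so that $\ell\cdot M_1=0$ $\mathbb P$-a.s. By (P), for a.e. $x\in\Lambda$,

$$\ell\cdot\big(x-v+\chi(\tau_x\eta_1)-\chi(\eta_0)\big)=0\qquad\mathbb P\text{-a.s.}$$

Both $\tau_x\eta_1$ and $\eta_0$ have law $\mu$ under $\mathbb P$. Taking expectations gives $\ell\cdot x=\ell\cdot v$ for a.e. $x\in\Lambda$. Under the stated condition on $\Lambda$, this forces $\ell=0$. ∎

## 4. Proof of Theorem A

**Parts 1–3.** The quenched probability $p(\omega,x)=P^\omega(X_1=x)$ equals

$$\sum_{k\ge0}\ \sum_{z_1+\dots+z_k=x}\ \int_{0<t_1<\dots<t_k<1}e^{-\int_0^1\sum_zr(\tau_{x(t)}\eta_t,z)\,dt}\prod_{i=1}^kr(\tau_{x(t_i-)}\eta_{t_i},z_i)\,dt_1\cdots dt_k,\tag{7}$$

where $x(t)=\sum_{t_i\le t}z_i$. So both $p$ and $q=\mathbb E[p\mid\eta_0,\eta_1]$ are bounded by the summable function $a=\sum_k\bar r^{*k}/k!$. Lemma 1 gives (D).

With $\lambda=\sum_z\bar r(z)$, formula (7) also gives

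$$p(\omega,0)\ge e^{-\lambda},\qquad p(\omega,z)\ge e^{-\lambda}\int_0^1r(\eta_t,z)\,dt.\tag{8}$$

Thus (P) always holds with $\Lambda=\{0\}$. Under the hypothesis of part 3, it holds with $\Lambda=\{0,z_1,\dots,z_d\}$ for a basis $z_1,\dots,z_d$ of $\mathbb R^d$.

Uniformly in $\omega$, the variable $\sup_{t\le1}|X_t|$ is stochastically dominated by a compound Poisson variable with jumps $|z|$ at rate $\bar r(z)$. This has a finite second moment by (R). Theorem 2 and Proposition 3 now give parts 2 and 3, and part 1 at integer times.

For $t\in[0,1]$, the analogue $T_t$ of $T$ for time $t$ is uniformly bounded on $L^2(\mu)$, by the same domination. It commutes with $T$, so $T_th=h$ by (2). Part 1 follows for all $t$.

**Part 4.** For a weight $w$ on $\mathbb Z^d$, define $T[w]$ by

$$\langle T[w]f,g\rangle=\sum_xw(x)\,\mathbb E[f(\eta_0)\,p(\omega,x)\,g(\tau_x\eta_1)].$$

Its norm on $L^2(\mu)$ is at most $\sum_x|w(x)|\sup_\omega|p(\omega,x)|$.

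Insert the rates $(1-u)r_0+ur_1$, with $u\in\mathbb C$, into (7). The result is entire in $u$. On bounded sets of $u$, it is bounded by a deterministic summable function of $x$ with finite second moment. Hence $T[w]$ is entire in operator norm whenever $w$ is a polynomial of degree at most two.

The identity $\sum_xp(\omega,x)=1$ persists by analytic continuation, so $T$ preserves $L^2_0$ for all $u$. By (2), $I-T$ is invertible on $L_0^2$ for $u\in[0,1]$. Its inverse $\mathcal R$ is thus holomorphic in a neighbourhood of $[0,1]$. So are

$$h=1+\mathcal R(T1-1),\qquad v_i=\mu(T[x_i]h).$$

By (6), $\Sigma=\lim n^{-1}\operatorname{Cov}_\nu(X_n)$. Summing the covariances of the increments gives

$$\Sigma_{ij}=\mu(T[x_ix_j]h)-v_iv_j+S_{ij}+S_{ji},\qquad S_{ij}=\mu\big(T[x_j]\,\mathcal R\,(T[x_i]h-v_ih)\big).$$

This expression is holomorphic too.

**Part 5.** We use Nagaev's spectral method. The family $T[e^{\theta\cdot x}]$ is holomorphic near $\theta=0$. By (2), $1$ is a simple eigenvalue of $T$, and the rest of the spectrum lies in a smaller disc.

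Analytic perturbation theory [Ka, Ch. VII] gives a leading eigenvalue $\lambda(\theta)$ with $\lambda(0)=1$ and $\partial_i\lambda(0)=\mu(T[x_i]h)=v_i$. For small real $\theta$ it follows that

$$\mathbb E\,e^{\theta\cdot X_n}=\mu\big(T[e^{\theta\cdot x}]^n1\big)\le C|\lambda(\theta)|^n\le Ce^{n\theta\cdot v+Cn|\theta|^2}.$$

Apply the exponential Chebyshev inequality with $\theta=\pm c\varepsilon e_i$, $i=1,\dots,d$, for a small constant $c$. ∎

## 5. Proof of Theorem B

We use two walks in one environment, as in [BS, DKL], to prove that for some $\delta>0$

$$\mathbb E_\nu|E^\omega X_n-nv|^2=O(n^{1-\delta}).\tag{9}$$

Let $X,Y$ be independent given $\omega$, and let $\mathcal F_k$ be the history of $(\omega,X,Y)$ up to time $k$. For large $n$, put $R=n^{1/6}$ and $m=\lceil\log^2n\rceil$.

**Step 1: evaluation at the walkers' positions.** We claim that, for every measurable $G$ and uniformly in $k$,

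$$\mathbb E_\nu|G(\eta_k,X_k,Y_k)|\le C\sup_{x,y}\|G(\cdot,x,y)\|_2.\tag{10}$$

Let $u_k^{x,y}$ be the $\mu$-density of $\mathbb P_\nu(\eta_k\in\cdot\,,X_k=x,Y_k=y)$, and let $U_k=\sum_{x,y}\|u_k^{x,y}\|_2$. Then $U_0=\|h\|_2$.

By Lemma 1, the quenched $s$-step probabilities are bounded by $a_s$. The Markov property and (G) therefore give

$$\|u_{k+s}^{x,y}\|_2\le\sum_{x',y'}a_s(x-x')\,a_s(y-y')\big(\|u_k^{x',y'}\|_1+\rho(s)\|u_k^{x',y'}\|_2\big).$$

Summing, $U_{k+s}\le N_s^2(1+\rho(s)U_k)$ for all $k\geq0$ and $s\ge1$. Since $N_s^2\rho(s)\to0$, we get $\sup_kU_k<\infty$. Cauchy–Schwarz gives (10).

**Step 2: the walkers are rarely close.** We claim that

$$\sum_{k<n}\mathbb P_\nu(|X_k-Y_k|\le R)\le Cm\,n^{2/3}.\tag{11}$$

Let $\ell=z_0/|z_0|$ and $D_k=\ell\cdot(M_k^X-M_k^Y)$, where $M^X,M^Y$ are the martingales (6) of the two walks. Then $D$ is an $(\mathcal F_k)$-martingale with increments bounded in $L^2$. Define

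$$w(\omega)=\inf_{y\in\mathbb Q}E^\omega\big[(\ell\cdot M_1-y)^2\wedge1\big],\qquad W=\mathbb E[w\mid\eta_0].$$

By (8), both $X_1=0$ and $X_1=z_0$ have positive $P^\omega$-probability a.s. The corresponding values of $\ell\cdot M_1$ differ by

$$|z_0|+\ell\cdot\chi(\tau_{z_0}\eta_1)-\ell\cdot\chi(\eta_1),$$

which has $\mathbb P$-mean $|z_0|\ne0$. Thus $w>0$ with positive probability, and $\nu(W)>0$. Conditioning first on $\mathcal F_k$, $\omega$ and the whole path of $Y$, we obtain

$$\mathbb E_\nu\big[(D_{k+1}-D_k)^2\wedge1\mid\mathcal F_k\big]\ge W(\xi^X_k).$$

The convex function $\Phi(y)=(R^2+y^2)^{1/2}$ has $\Phi''\ge c/R$ on $[-6R,6R]$. Hence

$$\Phi(y+\Delta)-\Phi(y)-\Phi'(y)\Delta\ge\frac cR\,(\Delta^2\wedge1)\,\mathbf 1_{|y|\le5R}.$$

Apply this to the increments of $D$, take expectations and sum. Since $\Phi(y)-\Phi(0)\le|y|$,

$$\sum_{k<2n}\mathbb E_\nu\big[W(\xi_k^X);\,|D_k|\le5R\big]\le CR\,\mathbb E_\nu|D_{2n}|\le CR\sqrt n.\tag{12}$$

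By (5) and Chebyshev's inequality for $D_{k+m}-D_k$,

$$\begin{aligned}\nu(W)\,\mathbb P_\nu(|D_k|\le3R)&\le\mathbb E_\nu[W(\xi^X_{k+m});\,|D_k|\le3R]+Ce^{-cm}\\&\le\mathbb E_\nu[W(\xi^X_{k+m});\,|D_{k+m}|\le5R]+CmR^{-2}+Ce^{-cm}.\end{aligned}$$

Also, (6) and $\chi\in L^2(\nu)$ give

$$\mathbb P_\nu(|X_k-Y_k|\le R)\le\mathbb P_\nu(|D_k|\le3R)+CR^{-2}.$$

Summing over $k<n$ and using (12) proves (11).

**Step 3: proof of (9).** Put $A_i=X_{i+1}-X_i-v$ and $A_j'=Y_{j+1}-Y_j-v$. The left side of (9) equals $\sum_{i,j<n}\mathbb E_\nu[A_i\cdot A'_j]$.

If $j>i+m$, then $\mathbb E_\nu[A'_j\mid\mathcal F_{i+1}]=Q^{j-i-1}(b-v)(\xi^Y_{i+1})$, so the term is $O(e^{-cm})$ by (5). The case $i>j+m$ is symmetric. Pairs with $|i-j|\le m$ and $\min(i,j)<m$ contribute $O(m^2)$ in total.

For each remaining pair, put $k=\min(i,j)-m$. The functions $g_l(\omega)=E^\omega[X_{l+1}-X_l]-v$ are uniformly bounded. We have $\mathbb E_\nu[A_i\cdot A'_j\mid\mathcal F_k]=G(\eta_k,X_k,Y_k)$, where

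$$G(\eta_0,x,y)=\mathbb E\big[g_{i-k}(\tau_x\omega)\cdot g_{j-k}(\tau_y\omega)\mid\eta_0\big].$$

The indices $i-k$ and $j-k$ lie in $[m,2m]$. For $l$ in this range, two facts hold.

- The conditional mean $\mathbb E[g_l\mid\eta_0]=Q^l(b-v)$ has $L^2(\mu)$-norm $O(e^{-cm})$.
- Discarding paths with more than $Cm$ jumps before time $2m+1$ changes $g_l$ uniformly by $O(e^{-cm})$, by a Poisson tail bound. The truncated function depends on $\omega$ only in $[0,L]\times B(0,L)$, with $L=O(m)$.

Together with (F), these give, for $|x-y|>R$,

$$\|G(\cdot,x,y)\|_2^2\le C\|G(\cdot,x,y)\|_1\le Cm^\alpha R^{-\beta}.$$

Applying (10) to $G\mathbf 1_{|x-y|>R}$, we get

$$|\mathbb E_\nu[A_i\cdot A_j']|\le C\,\mathbb P_\nu(|X_k-Y_k|\le R)+Cm^{\alpha/2}R^{-\beta/2}.$$

Each $k$ arises from $O(m)$ pairs. By (11), the whole sum is

$$O\big(m^2n^{2/3}+m^{1+\alpha/2}n^{1-\beta/12}\big),$$

which proves (9).

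**Step 4: conclusion.** We use the following theorem of Derriennic–Lin and Rassoul-Agha–Seppäläinen, in the vector form of [RS, Theorem 2 and the remarks following it].

> Let $(Z_k)$ be a stationary ergodic Markov chain with kernel $\Pi$ and marginal $\pi$. Let $g\in L^p(\pi;\mathbb R^d)$, $p>2$, have mean zero. Suppose $\|\sum_{k<n}\Pi^kg\|_{L^2(\pi)}=O(n^\vartheta)$ for some $\vartheta<1/2$. Then, for $\pi$-a.e. starting point, $n^{-1/2}\sum_{k<\lfloor nt\rfloor}g(Z_k)$ converges in law to a Brownian motion whose covariance does not depend on the starting point.

Take $Z_k=\big((\tau_{X_k}\eta_{k+t})_{t\ge0},\,X_{k+1}-X_k\big)$ and $g(\omega,z)=z-v$. This is a Markov chain. Under $\mathbb P_\nu$ it is stationary and ergodic, being a factor of $(\Theta_k)$. The function $g$ has all moments. Moreover,

$$\sum_{k<n}\Pi^kg(Z_0)=(X_1-v)+\big(E^{\omega_1}X_{n-1}-(n-1)v\big),$$

where $\omega_1$, the first component of $Z_1$, has the same $\mathbb P_\nu$-law as $\omega$. So (9) verifies the hypothesis.

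Since $\mathbb P_\nu$ and $\mathbb P$ are equivalent, the invariance principle holds under $P^\omega$ for a.e. $\omega$. Non-integer times are handled as in Proposition 3. Averaging over $\omega$ identifies the covariance as $\Sigma$. ∎

## 6. Proof of Theorem C

Here $\mathbb G=\mathbb R^d$ and $\Omega=C^1(\mathbb R^d;\mathbb R^d)$. We verify the hypotheses of Proposition 3. The standard Gaussian facts used below are in [Bo, J].

### 6.1 Mixing and moments

In the spectral representation, for $s\ge0$,

$$\mathbb E\big[V(t+s,x)\mid\eta_u,\ u\le t\big]=\int e^{-\gamma(k)s}e^{ik\cdot x}\,\hat V(t,dk).$$

Thus $\eta$ is Markov, and the Gaussian spaces spanned by $\eta_0$ and $\eta_s$ have maximal correlation at most $e^{-\gamma_0s}$. The Wiener chaos decomposition gives (G). Nelson's hypercontractivity theorem gives

$$\mathbb E|f(\eta_0)g(\eta_1)|\le\|f\|_{1+\varrho}\|g\|_{1+\varrho},\qquad\varrho=e^{-\gamma_0}<1.\tag{13}$$

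Let $K=\sup_{t\in[0,1],\,x}|V(t,x)|(1+|x|)^{-1/2}$. By Fernique's theorem, stationarity and a sum over unit cubes, $K$ has all moments. The equation for $X$ then shows that there is no explosion and that

$$\sup_{t\le1}|X_t|\le1+K^2+2\sigma\sup_{t\le1}|B_t|.$$

So $\sup_{t\leq1}|X_t|$ has all moments.

### 6.2 The controls

The Cameron–Martin space $\mathcal H$ of $V$ consists of the fields $H(t,x)=\int e^{ik\cdot x}\hat R(dk)\,u(t,k)$, where $u(t,-k)=\overline{u(t,k)}$ and

$$\|H\|_{\mathcal H}^2=\int dt\int\frac{(\partial_tu)^*\hat R(dk)\,\partial_tu+\gamma(k)^2\,u^*\hat R(dk)\,u}{2\gamma(k)}<\infty.$$

Its elements are bounded and continuous. Since $\gamma(k)\ge\gamma_0$, it is stable under multiplication by bounded Lipschitz functions of $t$.

Put $R_M(x)=\int_{\{|k|\le M,\,\gamma(k)\le M\}}e^{ik\cdot x}\hat R(dk)$. Fix $M$ so that $R_M(0)$ is invertible, and set $\Psi(x)=R_M(x)R_M(0)^{-1}$. Choose $r\in(0,1]$ with $\|\Psi(x)-I\|\le1/4$ for $|x|\le4r$.

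Let $\varphi\ge0$ be smooth and supported in $(0,1)$, with $\int\varphi=1$. For $y,a\in\mathbb R^d$, define

$$H_a(t,x)=\varphi(t)\,\Psi(x-y)\,a.$$

Then $\|H_a\|_{\mathcal H}\le C\|\varphi\|_{H^1}|a|$. Gaussian projection onto these $d$ directions gives

$$V=V'+H_\zeta,\tag{14}$$

where $\zeta$ is independent of $(V',B)$ and has density proportional to $\exp(-\frac12\|H_a\|^2_{\mathcal H})$. This density is positive and bounded by $C\|\varphi\|_{H^1}^d$. Since $\varphi(0)=\varphi(1)=0$, the field $V'$ determines $(\eta_0,\eta_1)$.

### 6.3 Condition (D)

**Lemma 4.** *The conditional density $q$ exists, and $\int\|q(\eta_0,\eta_1,x)\|_{L^p(\mathbb P)}\,dx<\infty$ for every $1\leq p<\infty$.*

*Proof.* Partition $\mathbb R^d$ into cubes $C_y$ of diameter $r$ with centres $y$, and fix one of them. For $j\ge1$ and $\delta=2^{-j}$, let $E_j$ be the event that

$$\delta\sup_{t\in[1-\delta,1],\,|x-y|\le4r}\big(|V|+\|\nabla V\|\big)\le\frac r{10},\qquad\sigma\sup_{t,t'\in[1-\delta,1]}|B_t-B_{t'}|\le\frac r2.$$

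Let $J$ be the first $j$ for which $E_j$ occurs. Gaussian tail bounds give $\mathbb P(J\ge j)\le C\exp(-c2^j)$, uniformly in $y$.

For given $j$, use (14) with $\varphi$ supported in $(1-\delta,1)$ and $\|\varphi\|_{H^1}\le C\delta^{-3/2}$. Freeze $(V',B)$, which determines $x_0=X_{1-\delta}$. Let $X^a$ be the trajectory in the field $V^a=V'+H_a$, and let $\mathcal A$ be the set of $a$ for which $(V^a,B)$ satisfies $E_j$.

For $a\in\mathcal A$, a trajectory that meets $B(y,3r)$ during $[1-\delta,1]$ moves by less than $r$ in that interval. So $X_1^a\in C_y$ is possible only if $|x_0-y|\le2r$. In that case all $X^a$, $a\in\mathcal A$, stay in $B(y,3r)$ on $[1-\delta,1]$.

For $a,a'\in\mathcal A$, the difference $\Delta=X^a-X^{a'}$ vanishes at time $1-\delta$ and solves

$$\dot\Delta=V^a(t,X^a)-V^a(t,X^{a'})+\varphi(t)\Psi(X^{a'}-y)(a-a').$$

It follows that

$$\sup|\Delta|\le\tfrac1{10}\sup|\Delta|+\tfrac54|a-a'|,\qquad|\Delta_1-(a-a')|\le\tfrac1{10}\sup|\Delta|+\tfrac14|a-a'|\le\tfrac12|a-a'|.$$

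Thus $|X_1^a-X_1^{a'}|\ge\frac12|a-a'|$. For Borel $A\subset C_y$, the set $\{a\in\mathcal A:X_1^a\in A\}$ therefore has measure at most $2^d|A|$. Integrating over $\zeta$, and then conditioning on $(\eta_0,\eta_1)$, gives

$$\mathbb P(X_1\in A,\ J=j\mid\eta_0,\eta_1)\le C2^{3dj/2}|A|.$$

This conditional measure thus has a density $q^{y,j}\le C2^{3dj/2}$ on $C_y$, and $q=\sum_{y,j}q^{y,j}$. By Hölder's inequality,

$$\int_{C_y}\|q^{y,j}(x)\|_{L^p(\mathbb P)}dx\le C2^{3dj/2}\,\mathbb P(X_1\in C_y,J=j)^{1/p}\le C2^{3dj/2}e^{-c2^j/(2p)}\,\mathbb P(X_1\in C_y)^{1/(2p)}.$$

This is summable over $j$ and $y$, because $X_1$ has all moments. ∎

Choose $p$ so large that its conjugate exponent $p'$ satisfies $p_0:=p'(1+\varrho)<2$. Apply Hölder's inequality in (1), then (13) to $|f|^{p'}$ and $|g\circ\tau_x|^{p'}$, then Lemma 4. This gives

$$|\langle Tf,g\rangle|\le C\|f\|_{p_0}\|g\|_{p_0}.$$

Hence $\|Tf\|_2\le C\|f\|_{p_0}\le\frac12\|f\|_2+N\|f\|_1$, by interpolation and Young's inequality. This is (D).

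### 6.4 Condition (P)

We prove (P) with $\Lambda=B(0,r)$. Use (14) with $y=0$ and any admissible $\varphi$. Let $F(a)$ be the position at time $1$ of the trajectory in the field $V+H_a$. Consider the event

$$E=\Big\{\int_0^1\sup_{|x|\le4r}|V(t,x)|\,dt<\frac r4,\quad\sigma\sup_{t\le1}|B_t|<\frac r4\Big\}.$$

On $E$, for $|a|\le2r$, the trajectory stays in $B(0,3r)$ and $|F(a)-a|\le r$. For $x\in\Lambda$, the map $a\mapsto x+a-F(a)$ thus sends the closed ball of radius $2r$ to itself. By Brouwer's theorem, the image of that ball under $F$ contains $\Lambda$. Also, $F$ is Lipschitz on the ball, by Gronwall's inequality.

Let $Z=\{x\in\Lambda:q(\eta_0,\eta_1,x)=0\}$. This set is determined by $V'$, and $\mathbb P(X_1\in Z)=0$. Since $\zeta$ has a positive density, almost surely $F(a)\notin Z$ for a.e. $a$. Lipschitz maps of $\mathbb R^d$ preserve null sets, so $|Z|=0$ a.s. on $E$.

It remains to show that every $A\in\sigma(\eta_0,\eta_1)$ with $\mathbb P(A)>0$ satisfies $\mathbb P(A\cap E)>0$. Applied to $A=\{|Z|>0\}$, this gives $|Z|=0$ a.s.

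View $V$ as a Gaussian element of the separable Banach space $L^1\big([0,1];C(\overline{B(0,4r)};\mathbb R^d)\big)$. Its support is the closure $\overline{\mathcal H}$ of $\mathcal H$ in this space. The measure $\mathbb P(A,\,V\in\cdot)$ has a nonempty closed support $\mathcal S\subset\overline{\mathcal H}$.

Let $\mathcal H_0=\{H\in\mathcal H:H(0,\cdot)=H(1,\cdot)=0\}$. Shifts by $\mathcal H_0$ leave $A$ unchanged, and they preserve null sets by the Cameron–Martin theorem. So $\mathcal S+\mathcal H_0\subset\mathcal S$.

Multiplying by cutoffs in time shows that $\mathcal H_0$ is dense in $\overline{\mathcal H}$. Hence $\mathcal S=\overline{\mathcal H}$, which contains $0$. Since $B$ is independent of $V$, we get $\mathbb P(A\cap E)>0$.

Thus (P) holds with $\Lambda$ a ball, and Proposition 3 proves Theorem C. ∎

## References

[Al] J. Allasia, *Law of large numbers for a finite-range random walk in a dynamic random environment with nonuniform mixing* (2024).

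[ABBT] J. Allasia, R. Baldasso, O. Blondel, A. Teixeira, *Random Markov property for random walks in random environments*, arXiv:2409.12515.

[ABF] L. Avena, O. Blondel, A. Faggionato, *Analysis of random walks in dynamic random environments via $L^2$-perturbations*, arXiv:1602.06322.

[AHR] L. Avena, F. den Hollander, F. Redig, *Law of large numbers for a class of random walks in dynamic random environments*, Electron. J. Probab. 16 (2011).

[BV] S. A. Bethuelsen, F. Völlering, *Limit laws for random walks in a dynamic path-cone mixing random environment*, arXiv:2303.06756.

[BHT] O. Blondel, M. R. Hilário, A. Teixeira, *Random walks on dynamical random environments with nonuniform mixing*, Ann. Probab. 48 (2020), 2014–2051.

[Bo] V. I. Bogachev, *Gaussian Measures*, AMS, 1998.

[BS] E. Bolthausen, A.-S. Sznitman, *On the static and dynamic points of view for certain random walks in random environment*, Methods Appl. Anal. 9 (2002).

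[CMRT] N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli, *Kinetically constrained spin models*, Probab. Theory Related Fields 140 (2008).

[DKL] D. Dolgopyat, G. Keller, C. Liverani, *Random walk in Markovian environment*, Ann. Probab. 36 (2008).

[DL] D. Dolgopyat, C. Liverani, *Non-perturbative approach to random walk in Markovian environment*, arXiv:0806.3236.

[FK] A. Fannjiang, T. Komorowski, *Turbulent diffusion in Markovian flows*, Ann. Appl. Probab. 9 (1999).

[HM1] M. Hairer, J. C. Mattingly, *Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing*, Ann. of Math. 164 (2006).

[HM2] M. Hairer, J. C. Mattingly, *Yet another look at Harris' ergodic theorem for Markov chains*, Progr. Probab. 63 (2011).

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

[KC] T. Komorowski, T. Chojecki, *Homogenization of an advection equation with locally stationary random coefficients*, arXiv:1809.02099.

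[KO] T. Komorowski, S. Olla, *On mobility and Einstein relation for tracers in time-mixing random environments*, J. Stat. Phys. 118 (2005).

[KPS] T. Komorowski, S. Peszat, T. Szarek, *On ergodicity of some Markov processes*, Ann. Probab. 38 (2010).

[RS] F. Rassoul-Agha, T. Seppäläinen, *An almost sure invariance principle for additive functionals of Markov chains*, arXiv:math/0411603.

[RV] F. Redig, F. Völlering, *Random walks in dynamic random environments: a transference principle*, Ann. Probab. 41 (2013).
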